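\documentclass{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ad}{\mathsf{AD}}
\newcommand{\adp}{\mathsf{AD}^+}
\newcommand{\zf}{\mathsf{ZF}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\dc}{\mathsf{DC}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\bGd}{\check{\boldsymbol{\Gamma}}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\res}{{\restriction}}
\newcommand{\concat}{{}^\smallfrown}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title{Determinacy of Ordinal Games below the Supremum of the Suslin Cardinals}
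\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Say that $\lambda$-determinacy holds if, for every continuous $\pi\colon\lambda^\omega\to\omega^\omega$ and every set of reals $A$, the game on the ordinal $\lambda$ with payoff $\pi^{-1}(A)$ is determined. One of the axioms of $\adp$ asserts this for all $\lambda<\Theta$, and it is a long-standing question whether that axiom follows from $\ad$. We answer the question positively, in $\zf+\dc$, for every $\lambda$ below the supremum $\kappa$ of the Suslin cardinals. In $\zf$ alone we show that $\ad$ is equivalent to $\omega_1$-determinacy, and indeed to $\lambda$-determinacy for any infinite $\lambda<\Theta^{L(\R)}$. These results come from a general theorem which replaces an arbitrary payoff by one that is projective in a prewellordering of length $\lambda$. We also show that if every set of reals is $\infty$-Borel and $\adp$ fails, then $\kappa$ is exactly the first ordinal at which determinacy fails. Whether $\ad$ implies $\lambda$-determinacy for $\kappa\le\lambda<\Theta$ remains open.
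\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

In 1964, Mycielski \cite{Mycielski} observed that the axiom of determinacy, $\ad$, becomes inconsistent if the players are allowed to play countable ordinals in place of integers. Games on ordinals have nevertheless become a basic tool in descriptive set theory, because a strategy in such a game is a tree on ordinals, and so yields a Suslin representation. The following well-known example shows why their payoffs have to be restricted.

\begin{example}\label{ex:undetermined}
Let I play an infinite ordinal $\alpha<\omega_1$, and let II then play the digits of a real. II wins if this real codes a wellordering of type $\alpha$. Clearly I has no winning strategy. A winning strategy for II would give an $\omega_1$-sequence of distinct reals, and there is no such sequence under $\ad$.
\end{example}

In this game the winner depends on the actual ordinal played. One avoids the example by requiring that the winner depend only on a real which is read off continuously from the run. Thus \emph{$\lambda$-determinacy} is the assertion that for every continuous $\pi\colon\lambda^\omega\to\omega^\omega$ and every $A\subseteq\omega^\omega$, the game on $\lambda$ with payoff $\pi^{-1}(A)$ is determined. \emph{Ordinal determinacy} is $\lambda$-determinacy for all $\lambda<\Theta$. It is one of the three axioms making up Woodin's theory $\adp$, which Woodin conjectured to follow from $\ad$ (see \cite[\S2.1]{Sargsyan}). Does $\ad$ at least imply ordinal determinacy? This is open even in the presence of $\dc$; see \cite[\S2]{IkegamiTrang}.

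The classical positive results restrict either the payoff or the universe. By work of Kechris, Kleinberg, Moschovakis and Woodin \cite{KKMW,MoschovakisOrdinal}, the game is determined if $A$ is Suslin and co-Suslin. Ordinal determinacy follows from this by reflection if $V=L(\R)$. More generally, it holds whenever the Suslin cardinals are closed below $\Theta$, but that hypothesis is equivalent to $\adp$. Harrington and Kechris \cite{HarringtonKechris} obtained determinacy for games in which the ordinals are played through real codes. A strategy in such a game may depend on the codes, so it need not give a strategy on the ordinals. We have not found in the literature a proof of $\lambda$-determinacy from $\ad$ for any uncountable $\lambda$.

Our method comes from a different subject. Crone, Fishman and Jackson \cite[\S3]{CFJ} proved from $\ad$ that Schmidt's game on the line, with a fixed initial radius, is determined for every target set. They build on Becker's treatment \cite{Becker} of the Banach games studied by Freiling \cite{Freiling}. They first show that strategies can be simplified until each is coded by a real. They then let the players of an integer game play codes for entire strategies. A winning strategy in this integer game singles out a definable part of the target set or of its complement, and it suffices to solve the original game for that part. We apply this idea to ordinal games, where the Coding Lemma supplies the codes. The codes serve only to change the payoff, so the strategy we end up with is a strategy on the ordinals themselves.

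In \S\ref{sec:background} we fix notation and state the known results that we use.

In \S\ref{sec:mr} we prove our main results. Theorems~\ref{thm:blocking} and~\ref{thm:transfer} show that $\lambda$-determinacy for arbitrary sets follows from $\lambda$-determinacy for the sets projective in one prewellordering of length $\lambda$. We deduce that \emph{$\ad+\dc$ implies $\lambda$-determinacy for every $\lambda$ below the supremum $\kappa$ of the Suslin cardinals} (Theorem~\ref{thm:main}). We also show that $\lambda$-determinacy is absolute between $V$ and any inner model $M$ containing the reals with $\lambda<\Theta^M$. Consequently \emph{$\zf+\ad$ proves $\lambda$-determinacy for all $\lambda<\Theta^{L(\R)}$}, and in particular for $\omega_1$, $\omega_2$, and all the projective ordinals (Corollary~\ref{cor:lr}).

In \S\ref{sec:or} we study games on $\kappa$ itself. We show that if every set of reals is $\infty$-Borel, then \emph{either $\adp$ holds, or $\lambda$-determinacy holds exactly when $\lambda<\kappa$} (Corollary~\ref{cor:threshold}). So extending Theorem~\ref{thm:main} by even one ordinal would show that, over $\zf+\dc+\ad$, ordinal determinacy is redundant in $\adp$.

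We do not settle the full problem: our results leave open the case $\kappa\le\lambda<\Theta$. In \S\ref{sec:questions} we discuss this and some related questions.

\section{Background}\label{sec:background}

We write $\R$ for $\omega^\omega$, and identify finite and countable sequences of reals with reals. The letter $\lambda$ always denotes an infinite ordinal. A result labelled $\ad$ is a theorem of $\zf+\dc+\ad$. A result labelled $\zf+\ad$ does not use $\dc$, though it may use countable choice for sets of reals, which follows from $\ad$.

\subsection{Games}

For $B\subseteq\lambda^\omega$, the game $G(B)$ is played by I and II alternately choosing ordinals below $\lambda$, with I moving first. I wins if the resulting run is in $B$.

We identify a strategy with the tree of positions which follow it. So a \emph{strategy for I} is a nonempty tree $\sigma\subseteq\lambda^{<\omega}$ in which each node of even length has exactly one immediate successor, and each node of odd length has all possible immediate successors. Strategies for II are defined with the parities reversed. We write $[\sigma]$ for the set of branches of $\sigma$. If $\sigma$ and $\tau$ are strategies for I and II, then $[\sigma]\cap[\tau]$ has a single element, denoted $\sigma*\tau$.

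Note that $\lambda$-determinacy implies $\lambda'$-determinacy for $\lambda'<\lambda$, since moves which are too large can be read as $0$. In particular it implies $\ad$.

\subsection{Determinacy and Pointclasses}

As usual, $\Theta$ is the supremum of the lengths of the prewellorderings of $\R$. A set is \emph{projective in} $A$ if it can be obtained from $A$ and the Borel sets by continuous preimages, finite Boolean operations, and quantification over $\R$ and $\omega$. If a prewellordering $\preceq$ of $\R$ is understood, $|x|$ denotes the rank of $x$ in it. We use Moschovakis's Coding Lemma \cite[\S7D]{Moschovakis} in the following form.

\begin{theorem}[$\zf+\ad$]\label{thm:coding}
Let $\preceq$ be a prewellordering of $\R$ of length $\lambda$. There is a set $U\subseteq\R\times\R^{<\omega}$, projective in $\preceq$, such that for every $X\subseteq\lambda^{<\omega}$ there is a $z\in\R$ with
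\[
U_z=\{(x_0,\dots,x_{n-1})\colon (|x_0|,\dots,|x_{n-1}|)\in X\}.
\]
\end{theorem}

In this situation we say that $z$ \emph{codes} $X$.

A subset of $\lambda^\omega$ is \emph{$\nu$-Suslin} if it is the projection $p[T]$ of a tree $T$ on $\lambda\times\nu$. It is \emph{Suslin} if it is $\nu$-Suslin for some $\nu$, and \emph{co-Suslin} if its complement is Suslin. A cardinal $\nu$ is a \emph{Suslin cardinal} if some set of reals is $\nu$-Suslin, but not $\nu'$-Suslin for any $\nu'<\nu$. Throughout the paper, $\kappa$ denotes the supremum of the Suslin cardinals.

\begin{theorem}[$\ad$]\label{thm:classical}
\leavevmode
\begin{enumerate}
\item A set projective in a Suslin, co-Suslin set of reals is Suslin and co-Suslin \cite[\S6C]{Moschovakis}.
\item (Kunen--Martin) A $\nu$-Suslin wellfounded relation on $\R$ has rank less than $\nu^+$ \cite[\S2G]{Moschovakis}.
\item If $\lambda<\Theta$ and $B\subseteq\lambda^\omega$ is Suslin and co-Suslin, then $G(B)$ is determined \cite{KKMW,MoschovakisOrdinal}.
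\end{enumerate}
\end{theorem}

For a pointclass $\bG$ with dual $\bGd$, let $\delta(\bG)$ be the supremum of the lengths of the prewellorderings in $\bG\cap\bGd$. The next theorem collects standard results of Kechris, Martin, Moschovakis and Steel; see \cite[\S\S2--3]{Jackson}.

\begin{theorem}[$\ad$]\label{thm:scales}
Suppose there is no largest Suslin cardinal. Then each Suslin set of reals belongs to $\bG\cap\bGd$ for some non-selfdual pointclass $\bG$ which has the scale property and is closed under $\forall^{\R}$ and finite unions and intersections. For any such $\bG$, the sets in $\bG$ are $\delta(\bG)$-Suslin, the relations in $\bG$ have uniformizations in $\bG$, and $\bG\cap\bGd$ is closed under wellordered unions of length less than $\delta(\bG)$.
\end{theorem}

An \emph{$\infty$-Borel code of length $\xi$} is a sequence $S=\langle S(i)\colon i\le\xi\rangle$ in which each $S(i)$ has one of the three forms below. It determines sets $X_i\subseteq\R$ by recursion.
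\begin{itemize}
\item If $S(i)=(0,n,m)$ with $n,m\in\omega$, then $X_i=\{x\colon x(n)=m\}$.
\item If $S(i)=(1,k)$ with $k<i$, then $X_i=\R\setminus X_k$.
\item If $S(i)=(2,I)$ with $I\subseteq i$, then $X_i=\bigcup_{k\in I}X_k$.
\end{itemize}
We say that $S$ codes $X_\xi$, and that a set with such a code is \emph{$\infty$-Borel}. We call a code \emph{short} if its length is less than $\kappa$.

\begin{lemma}[$\ad$]\label{lem:delta}
Suppose there is no largest Suslin cardinal, and let $\bD$ be the class of Suslin sets of reals.
\begin{enumerate}
\item Every set projective in a member of $\bD$ is in $\bD$. Every relation in $\bD$ has a uniformization in $\bD$.
\item For each $\lambda<\kappa$ there is a prewellordering of $\R$ of length $\lambda$ in $\bD$. Every wellfounded relation in $\bD$ has rank less than $\kappa$.
\item If $S$ is a short code of length $\xi$, then each $X_i$ is in $\bD$. For any prewellordering of $\R$ in $\bD$, the set $\{(w,x)\colon |w|\le\xi\text{ and }x\in X_{|w|}\}$ is also in $\bD$.
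\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:scales}, $\bD$ is the union of the classes $\bG\cap\bGd$ described there, and each such $\bG$ is contained in $\bD$. With Theorem~\ref{thm:classical}(1) this gives (1).

Given $\lambda<\kappa$, some Suslin set is not $\lambda$-Suslin, and any such $\bG$ containing it has $\delta(\bG)>\lambda$. This gives the first part of (2). The second part follows from the Kunen--Martin theorem, as $\kappa$ is a limit of cardinals.

For (3), choose $\bG$ so that $\delta(\bG)>\xi+1$ and the prewellordering is in $\bG\cap\bGd$. By induction each $X_i$ is in $\bG\cap\bGd$. Hence so is $\bigcup_{i\le\xi}\{w\colon|w|=i\}\times X_i$.
\end{proof}

We also use the following familiar consequences of $\ad$. A wellorderable set of reals is countable. Every subset of a Polish space has the Baire property, and a wellordered union of meager sets is meager. The cones of Turing degrees generate a countably complete ultrafilter, the \emph{Martin measure}. Finally, by a lemma of Martin, whenever $2^\omega$ is partitioned into countably many pieces, one piece contains all branches of a \emph{pointed} perfect tree (see \cite{MSS}). Pointed means that each branch computes the tree. Every degree above the degree of such a tree is then the degree of one of its branches.

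\subsection{The axiom $\adp$}

The theory $\adp$ consists of $\dc_{\R}$, ordinal determinacy, and the statement that every set of reals is $\infty$-Borel. See \cite{Larson} and \cite[\S9.1]{Woodin} for its development. Under $\ad$ the Suslin cardinals are closed below their supremum \cite[\S3]{Jackson}, and $\adp$ is equivalent to their being closed below $\Theta$ (see \cite{Ketchersid,Larson} and \cite[\S2]{IkegamiTrang}). These results of Steel and Woodin have the following consequence.

\begin{theorem}[$\ad$]\label{thm:steelwoodin}
If $\adp$ fails, then $\kappa<\Theta$ and there is no largest Suslin cardinal.
\end{theorem}

We also need to know what happens in $L(\R)$.

\begin{theorem}[$\zf+\ad$]\label{thm:lr}
$L(\R)$ satisfies $\dc$ \cite{KechrisDC} and ordinal determinacy \cite{KKMW,Larson}.
\end{theorem}

\section{Main Results}\label{sec:mr}

We begin with a general theorem about arbitrary subsets of $\lambda^\omega$. By Example~\ref{ex:undetermined} we cannot hope to show that one of the players has a winning strategy. We show instead that one player's strategies are all defeated by runs from a single definable set. The proof is the game of codes of \cite{Becker} and \cite[\S3]{CFJ}, with Theorem~\ref{thm:coding} taking the place of the simplification of strategies.

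\begin{definition}
Let $\preceq$ be a prewellordering of $\R$ of length $\lambda$, and let $C\subseteq\lambda^\omega$. We say $C$ is \emph{projective in $\preceq$} if the set
\[
C^*=\{(x_n)_{n\in\omega}\colon (|x_n|)_{n\in\omega}\in C\}
\]
is projective in $\preceq$. We say $C$ \emph{blocks} a player if $C\cap[\sigma]\ne\emptyset$ for every strategy $\sigma$ for that player.
\end{definition}

\begin{theorem}[$\zf+\ad$]\label{thm:blocking}
Let $\preceq$ be a prewellordering of $\R$ of length $\lambda$, and let $B\subseteq\lambda^\omega$. There is a set $C\subseteq\lambda^\omega$, projective in $\preceq$, such that one of the following holds.
\begin{enumerate}
\item $C\subseteq B$ and $C$ blocks II.
\item $C\cap B=\emptyset$ and $C$ blocks I.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $U$ as in Theorem~\ref{thm:coding}. Let $K_{\mathrm I}$ be the set of reals $z$ which code a strategy $\sigma_z$ for I. Let $K_{\mathrm{II}}$ be the set of reals $z$ which code a strategy $\tau_z$ for II. Every strategy has a code. To say that $z\in K_{\mathrm I}$ is to say that membership in $U_z$ depends only on ranks, and that the corresponding subset of $\lambda^{<\omega}$ satisfies the definition of a strategy for I. This needs only quantifiers over reals and integers. So $K_{\mathrm I}$, and likewise $K_{\mathrm{II}}$, is projective in $\preceq$.

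Consider the integer game $G^*$ in which I plays the digits of a real $z$ and II plays the digits of a real $z'$. If $z\notin K_{\mathrm I}$, then I loses. If $z\in K_{\mathrm I}$ and $z'\notin K_{\mathrm{II}}$, then II loses. Otherwise I wins exactly when $\sigma_z*\tau_{z'}\in B$. By $\ad$, the game $G^*$ is determined.

Suppose II has a winning strategy in $G^*$. It gives a continuous $w\colon\R\to\R$ such that for all $z\in K_{\mathrm I}$ we have $w(z)\in K_{\mathrm{II}}$ and $\sigma_z*\tau_{w(z)}\notin B$. Put
\[
C=\{\sigma_z*\tau_{w(z)}\colon z\in K_{\mathrm I}\}.
\]
Then $C\cap B=\emptyset$. Every strategy for I is some $\sigma_z$, so $C$ blocks I. Moreover
\[
\vec x\in C^*\iff \exists z\in K_{\mathrm I}\ \forall n\ \bigl(\vec x\res n\in U_z\cap U_{w(z)}\bigr),
\]
so $C$ is projective in $\preceq$. Thus (2) holds.

Suppose instead that I has a winning strategy in $G^*$. It gives a continuous $w$ such that for all $z'\in K_{\mathrm{II}}$ we have $w(z')\in K_{\mathrm I}$ and $\sigma_{w(z')}*\tau_{z'}\in B$. The set $C=\{\sigma_{w(z')}*\tau_{z'}\colon z'\in K_{\mathrm{II}}\}$ satisfies (1), for the same reasons.
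\end{proof}

To apply this to a payoff $\pi^{-1}(A)$, we need somewhat less than continuity of $\pi$.

\begin{definition}
A function $\pi\colon\lambda^\omega\to\R$ is \emph{$\lambda$-Suslin} if there is a tree $T$ on $\lambda\times\omega\times\lambda$ such that $\pi(r)=x$ if and only if $(r,x,b)\in[T]$ for some $b\in\lambda^\omega$.
\end{definition}

A continuous function has a closed graph, and so is $\lambda$-Suslin. Under $\dc$ every Borel function is $\lambda$-Suslin as well. Indeed, the $\lambda$-Suslin subsets of $\lambda^\omega\times\R$ include the open sets and the closed sets, and are closed under countable unions and intersections.

\begin{theorem}[$\zf+\ad$]\label{thm:transfer}
Let $\preceq$ be a prewellordering of $\R$ of length $\lambda$, and let $\pi\colon\lambda^\omega\to\R$ be $\lambda$-Suslin. Suppose $G(\pi^{-1}(A'))$ is determined for every $A'\subseteq\R$ projective in $\preceq$. Then $G(\pi^{-1}(A))$ is determined for every $A\subseteq\R$.
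\end{theorem}

\begin{proof}
Let $T$ be a tree for $\pi$, and let $C$ be given by Theorem~\ref{thm:blocking} for $B=\pi^{-1}(A)$. A real $x$ is in $\pi[C]$ if and only if there are $\vec y\in C^*$ and $\vec v\in\R^\omega$ such that
\[
\forall n\ \bigl((|y_i|)_{i<n},\ x\res n,\ (|v_i|)_{i<n}\bigr)\in T.
\]
We may regard $T$ as a subset of $\lambda^{<\omega}$, so it has a code by Theorem~\ref{thm:coding}. Hence $\pi[C]$ is projective in $\preceq$.

Suppose $C\subseteq\pi^{-1}(A)$ and $C$ blocks II. Let $A'=\pi[C]$, so that $A'\subseteq A$. Every strategy for II allows a run in $C\subseteq\pi^{-1}(A')$, so II has no winning strategy in $G(\pi^{-1}(A'))$. By hypothesis I has one, and it is also winning in $G(\pi^{-1}(A))$.

Otherwise $C\cap\pi^{-1}(A)=\emptyset$ and $C$ blocks I. Let $A'=\R\setminus\pi[C]$, so that $A\subseteq A'$. Every strategy for I allows a run in $C$, and such a run is not in $\pi^{-1}(A')$. So II has a winning strategy in $G(\pi^{-1}(A'))$, and it is also winning in $G(\pi^{-1}(A))$.
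\end{proof}

The complexity of $A$ has now disappeared from the problem, and only the size of $\lambda$ matters.

\begin{theorem}[$\ad$]\label{thm:suslinpwo}
Suppose there is a Suslin, co-Suslin prewellordering of $\R$ of length $\lambda$. Then $G(\pi^{-1}(A))$ is determined for every $\lambda$-Suslin function $\pi\colon\lambda^\omega\to\R$ and every $A\subseteq\R$.
\end{theorem}

\begin{proof}
Let $A'$ be projective in the prewellordering. By Theorem~\ref{thm:classical}(1), $A'$ is Suslin and co-Suslin. Since
\[
r\in\pi^{-1}(A')\iff\exists x\,(\pi(r)=x\text{ and }x\in A'),
\]
the set $\pi^{-1}(A')$ is a Suslin subset of $\lambda^\omega$. The same argument applies to its complement $\pi^{-1}(\R\setminus A')$. So $G(\pi^{-1}(A'))$ is determined by Theorem~\ref{thm:classical}(3), and Theorem~\ref{thm:transfer} applies.
\end{proof}

\begin{theorem}[$\ad$]\label{thm:main}
$\lambda$-determinacy holds for every $\lambda$ below the supremum of the Suslin cardinals.
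\end{theorem}

\begin{proof}
If there is a largest Suslin cardinal, then $\adp$ holds by Theorem~\ref{thm:steelwoodin}. Otherwise Lemma~\ref{lem:delta} provides a Suslin, co-Suslin prewellordering of length $\lambda$, and we apply Theorem~\ref{thm:suslinpwo}.
\end{proof}

It is a standard consequence of the Coding Lemma that ordinal determinacy passes down to inner models containing the reals. Theorem~\ref{thm:transfer} shows that it also passes up.

\begin{theorem}[$\zf+\ad$]\label{thm:absolute}
Let $M$ be an inner model of $\zf$ with $\R\subseteq M$, and let $\lambda<\Theta^M$. Then $\lambda$-determinacy holds in $M$ if and only if it holds in $V$.
\end{theorem}

\begin{proof}
Fix a prewellordering $\preceq$ of $\R$ of length $\lambda$ in $M$. All sets projective in $\preceq$ belong to $M$. By Theorem~\ref{thm:coding}, so do all subsets of $\lambda^{<\omega}$. Hence $M$ and $V$ have the same runs, the same strategies, and the same continuous functions $\pi\colon\lambda^\omega\to\R$.

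It follows that for $A'\in M$, the game $G(\pi^{-1}(A'))$ is determined in $M$ if and only if it is determined in $V$. This gives the downward direction. The upward direction follows from Theorem~\ref{thm:transfer}.
\end{proof}

Taking $M=L(\R)$ and using Theorem~\ref{thm:lr}, we obtain a result which needs no choice at all.

\begin{corollary}[$\zf$]\label{cor:lr}
For every infinite $\lambda<\Theta^{L(\R)}$, the axiom $\ad$ is equivalent to $\lambda$-determinacy. In particular, $\ad$ is equivalent to $\omega_1$-determinacy.
\end{corollary}

We end this section with an application, which also introduces notation for the next section. Let $\fA$ be a structure in a countable relational language. List the atomic formulas, including equalities, so that the $k$th one mentions only the first $k+1$ variables. For an infinite sequence $e$ of elements of $\fA$, let $\diag(e)\in2^\omega$ record which of these formulas $e$ satisfies. Then $\diag(e)\res n$ depends only on $e\res n$, and $\diag(e)$ determines the substructure $\fA\res\ran(e)$ up to isomorphism.

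The following says that every property of countable structures is decided on a closed unbounded set of countable substructures, as in Kueker's theory of countable approximations \cite{Kueker}.

\begin{corollary}[$\ad$]
Let $\fA$ be a structure in a countable relational language with universe $\lambda<\kappa$. Let $\mathcal K$ be any class of countable structures closed under isomorphism. There is an $f\colon\lambda^{<\omega}\to\lambda$ such that the substructures $\fA\res a$, for countable $a$ closed under $f$, are either all in $\mathcal K$ or all outside $\mathcal K$.
\end{corollary}

\begin{proof}
Let I win a run $e\in\lambda^\omega$ when $\fA\res\ran(e)\in\mathcal K$. This depends only on $\diag(e)$, so one player has a winning strategy by Theorem~\ref{thm:main}. Let $f$ give the moves of this strategy as a function of the opponent's previous moves. If $a$ is countable and closed under $f$, the opponent can enumerate $a$, and the resulting run has range $a$.
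\end{proof}

\section{Further Results regarding Games on $\kappa$}\label{sec:or}

We now show that $\kappa$-determinacy is of a different character: if there is no largest Suslin cardinal, it implies that every $\infty$-Borel set is Suslin. The argument adapts Woodin's method of strong $\infty$-Borel codes (see \cite{Ketchersid,Larson}), together with a category argument in the style of \cite{KechrisWoodin}. What we need in addition is that all the ordinals played stay below $\kappa$, so we give the proof in full.

Until Corollary~\ref{cor:threshold}, we assume that there is no largest Suslin cardinal, and we let $\bD$ be as in Lemma~\ref{lem:delta}.

We first replace $\infty$-Borel codes by systems of propositional clauses.

\begin{definition}\label{def:system}
A \emph{system} is a structure $\fA=(M,D,P,N,(E_{n,m})_{n,m\in\omega})$, where $D$ and the $E_{n,m}$ are unary relations, and $P$ and $N$ are binary relations. A set $t\subseteq M$ is a \emph{solution for} $x\in\R$ if the following hold.
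\begin{enumerate}
\item For all $n,m$ and all $v\in E_{n,m}$, we have $v\in t$ if and only if $x(n)=m$.
\item For every $c\in D$ there is a $v\in M$ such that either $P(c,v)$ and $v\in t$, or $N(c,v)$ and $v\notin t$.
\end{enumerate}
Let $\Sol(\fA)$ be the set of reals for which there is a solution.
\end{definition}

The members of $D$ are thought of as clauses, and $P$ and $N$ say which variables occur in a clause positively and negatively. If $z=\diag(e)$ for a sequence $e$ from some system $\fA$, we put $\Sol(z)=\Sol(\fA\res\ran(e))$. For other reals $z$ we put $\Sol(z)=\emptyset$. The relation $x\in\Sol(z)$ is analytic.

\begin{lemma}[$\ad$]\label{lem:system}
There is a definable map which assigns to each short code $S$, for a set $X$, a system $\fA$ with the following properties.
\begin{enumerate}
\item The universe of $\fA$ is a nonzero ordinal $\eta<\kappa$.
\item $X\subseteq\Sol(\fA)$.
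\item For every $f\colon\eta^{<\omega}\to\eta$ there is a countable $a\subseteq\eta$, closed under $f$, such that $\Sol(\fA\res a)\subseteq X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ have length $\xi$, with associated sets $X_i$. Take propositional variables $v_i$ for $i\le\xi$, and the following clauses, each written as a set of literals:
\begin{itemize}
\item $\{v_\xi\}$;
\item $\{v_i,v_k\}$ and $\{\neg v_i,\neg v_k\}$, whenever $S(i)=(1,k)$;
\item $\{\neg v_i\}\cup\{v_k\colon k\in I\}$, and $\{v_i,\neg v_k\}$ for each $k\in I$, whenever $S(i)=(2,I)$.
\end{itemize}
Suppose a truth assignment satisfies these clauses, and gives $v_i$ the truth value of ``$x(n)=m$'' whenever $S(i)=(0,n,m)$. By induction on $i$, it makes $v_i$ true exactly when $x\in X_i$. The first clause then gives $x\in X$.

List the variables and then the clauses in a canonical way, and identify each with its place in the list. The list has some length $\zeta<\kappa$, since $\kappa$ is a cardinal.

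For a Turing degree $d$, let $\R_d$ be the countable set of reals recursive in $d$. Put $v_i\sim_d v_k$ if $X_i\cap\R_d=X_k\cap\R_d$. Call two clauses $\sim_d$-equivalent if they become equal when equivalent variables are identified. No variable is equivalent to a clause. The classes of variables correspond to a wellorderable family of subsets of $\R_d$, so there are only countably many of them. The classes of clauses then correspond to a wellorderable family of subsets of a countable set of literals, so they are also countable in number.

Let $M_d\subseteq\zeta$ be the countable set of least members of the $\sim_d$-classes. We make it into a system $\fA_d$ as follows. The set $D$ consists of the clauses in $M_d$. We let $P(c,v)$ hold if $v$ is equivalent to a variable occurring positively in the clause $c$, and define $N$ in the same way for negative occurrences. We let $v\in E_{n,m}$ if $v\sim_d v_i$ for some $i$ with $S(i)=(0,n,m)$. Then
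\begin{equation}\label{eq:sandwich}
X\cap\R_d\subseteq\Sol(\fA_d)\subseteq X.
\end{equation}
Indeed, if $x\in X\cap\R_d$, then $t_{d,x}=\{v_i\in M_d\colon x\in X_i\}$ is a solution for $x$. Conversely, given a solution for any real $x$, we give each variable the value of the least member of its class. This is a truth assignment of the kind considered above, so $x\in X$.

Let $\fA$ be the ultraproduct of the $\fA_d$ by the Martin measure. Its elements are the classes $[g]$ of functions with $g(d)\in M_d$. Comparing values on a cone orders them linearly, and by $\dc$ this is a wellordering. We identify the universe of $\fA$ with its order type $\eta$. No choices have been made in defining $\fA$ from $S$.

\medskip
\emph{Proof of (1).} Fix a prewellordering of $\R$ of length $\zeta$ in $\bD$, and write $[y]$ for the degree of $y\in2^\omega$. The relation $x\in X_{|w|}$ is in $\bD$ by Lemma~\ref{lem:delta}(3). The relations saying that the variable $|w|$ occurs positively, or negatively, in the clause $|w'|$ are in $\bD$ by Theorem~\ref{thm:coding}. The relation $|w|\sim_{[y]}|w'|$ is projective in these. Hence the relation
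\[
\{|w_n|\colon n\in\omega\}=M_{[y]}
\]
between $y$ and $(w_n)_{n\in\omega}$ is in $\bD$. Every $y$ is in its domain, since $M_{[y]}$ is countable. Let $y\mapsto(F_n(y))_{n\in\omega}$ be a uniformization of it in $\bD$.

Let $Q$ be the set of pairs $(T,n)$ such that $T$ is a pointed perfect tree and, for branches $y$ of $T$, the ordinal $|F_n(y)|$ depends only on the degree of $y$. Each such pair defines a function $g_{T,n}$ on a cone by $g_{T,n}([y])=|F_n(y)|$.

Every element $[g]$ of $\fA$ is of the form $[g_{T,n}]$. To see this, partition $2^\omega$ according to the least $n$ with $|F_n(y)|=g([y])$, and take a pointed perfect tree inside one piece.

The set $Q$ and the relation $[g_{T,n}]<[g_{T',n'}]$ on $Q$ are projective in members of $\bD$, and so they are in $\bD$. This relation is wellfounded of rank $\eta$. Thus $\eta<\kappa$ by Lemma~\ref{lem:delta}(2).

\medskip
\emph{Proof of (2).} Let $x\in X$, and let $t$ be the set of $[g]$ such that $g(d)\in t_{d,x}$ on a cone. Condition (1) of Definition~\ref{def:system} is immediate. For condition (2), let $[g]\in D$. For each $d$ in a cone, let $h(d)$ be the least witness to that condition for $g(d)$ and $t_{d,x}$. Then $[h]$ is a witness for $[g]$ and $t$.

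\medskip
\emph{Proof of (3).} The set $Z=\{z\colon\Sol(z)\subseteq X\}$ is in $\bD$. Fix a tree $T$ on $\omega\times\nu$ with $p[T]=Z$. For each $d$, give $M_d^\omega$ the product of the discrete topologies. Comeager many $e\in M_d^\omega$ are onto $M_d$, and for these $\diag(e)\in Z$ by \eqref{eq:sandwich}.

Call a pair $(s,u)\in M_d^{<\omega}\times\nu^{<\omega}$ \emph{$d$-good} if $s$ is at least as long as $u$, and for comeager many $e$ extending $s$ there is a $b$ extending $u$ with $(\diag(e),b)\in[T]$. Thus $(\emptyset,\emptyset)$ is $d$-good.

Suppose $(s,u)$ is $d$-good and $v\in M_d$. For $\beta<\nu$, let $Y_\beta$ be the set of $e$ extending $s\concat v$ for which there is such a $b$ extending $u\concat\beta$. The union of the $Y_\beta$ is not meager, so some $Y_\beta$ is not meager. By the Baire property, there is then an $s'$ extending $s\concat v$ such that $(s',u\concat\beta)$ is $d$-good. We call the least such pair the \emph{extension of $(s,u)$ by $v$}.

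Using $\dc$, we define functions $d\mapsto(s_n(d),u_n(d))$ for $n\in\omega$, each defined on a cone and with $d$-good values. Start with $(\emptyset,\emptyset)$. At stage $n$, the length of $s_n(d)$ is constant on a cone, so $s_n$ represents a finite sequence $e_n$ from $\eta$. We select an ordinal $[g]<\eta$, and let $(s_{n+1}(d),u_{n+1}(d))$ be the extension of $(s_n(d),u_n(d))$ by $g(d)$. By the usual bookkeeping, we select these ordinals so that the range $a$ of $e=\bigcup_n e_n$ is closed under $f$.

By countable completeness, there is a single $d$ with two properties: all the pairs $(s_n(d),u_n(d))$ are defined and $d$-good, and $e_d=\bigcup_n s_n(d)$ satisfies the same atomic formulas in $\fA_d$ as $e$ does in $\fA$. Now $u_n(d)$ has length $n$, and $s_n(d)$ determines the first $n$ digits of the diagram of any extension. So goodness gives $(\diag(e_d)\res n,u_n(d))\in T$ for all $n$. Hence $\diag(e)=\diag(e_d)\in Z$, which means that $\Sol(\fA\res a)\subseteq X$.
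\end{proof}

\begin{theorem}[$\ad$]\label{thm:unions}
Assume $\kappa$-determinacy. Let $\langle S_\alpha\colon\alpha<\kappa\rangle$ be a sequence of short codes. Then the union $W$ of the sets they code is Suslin.
\end{theorem}

\begin{proof}
Let $\fA_\alpha$, with universe $\eta_\alpha$, be the system assigned to $S_\alpha$ by Lemma~\ref{lem:system}. Consider the following game on $\kappa$. First I plays $\alpha$. The players then alternately play $\beta_0,\beta_1,\dots$, beginning with II. Put $e(n)=\beta_n$ if $\beta_n<\eta_\alpha$, and $e(n)=0$ otherwise. Let $\pi$ send the run to $\diag(e)$, computed in $\fA_\alpha$. II wins the run $r$ if $\Sol(\pi(r))\subseteq W$. The function $\pi$ is continuous, so this game is determined.

Let $\sigma$ be a strategy for I, with first move $\alpha$. Let $f\colon\eta_\alpha^{<\omega}\to\eta_\alpha$ give the later moves of $\sigma$ as a function of II's moves, with values outside $\eta_\alpha$ replaced by $0$. Take $a$ as in Lemma~\ref{lem:system}(3). If II enumerates $a$ against $\sigma$, then $\ran(e)=a$, and II wins. So I has no winning strategy, and we may fix a winning strategy $\tau$ for II.

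The set $\{\pi(r)\colon r\in[\tau]\}$ is a continuous image of a closed subset of $\kappa^\omega$, so it is Suslin. Hence so is
\[
W'=\{x\colon\exists r\in[\tau]\ \ x\in\Sol(\pi(r))\}.
\]
Since $\tau$ is winning, $W'\subseteq W$.

Conversely, let $x$ be in the set coded by $S_\alpha$, and let $t$ be a solution for $x$ in $\fA_\alpha$. Let I play $\alpha$ against $\tau$. Whenever a member $c$ of $D$ appears in $e$, let I later play the least witness to Definition~\ref{def:system}(2) for $c$ and $t$. Then $t\cap\ran(e)$ is a solution for $x$ in $\fA_\alpha\res\ran(e)$, so $x\in W'$. Thus $W=W'$ is Suslin.
\end{proof}

The next lemma, a chain condition argument, lets us apply this to codes of any length.

\begin{lemma}[$\ad$]\label{lem:antichain}
Suppose some $\infty$-Borel set is not Suslin. Then there is a $\kappa$-sequence of short codes for nonempty, pairwise disjoint sets.
\end{lemma}

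\begin{proof}
Let $S$ code a set which is not Suslin, with associated sets $X_i$. Let $H=\mathrm{HOD}_S$, a model of $\zfc$. Which codes in $H$ code empty, equal, or disjoint sets in $V$ is ordinal definable, so this information is available in $H$.

Let $\chi\le\kappa$ be an infinite regular cardinal of $H$. We claim that $H$ contains a $\chi$-sequence of codes, each of length less than $\chi$, for nonempty, pairwise disjoint sets. Suppose not. We show by induction that each $X_i$ has a code in $H$ of length less than $\chi$. By Lemma~\ref{lem:delta}(3), this contradicts the choice of $S$.

The only nontrivial case is $X_i=\bigcup_{k\in I}X_k$. The sequence of least such codes for the sets $X_k$, $k<i$, is in $H$. So is the set
\[
J=\Bigl\{k\in I\colon X_k\not\subseteq\bigcup_{l\in I\cap k}X_l\Bigr\}.
\]
By the regularity of $\chi$ in $H$, the union of the $X_l$ over any initial segment of $J$ of order type less than $\chi$ has a code in $H$ of length less than $\chi$. If $J$ had order type at least $\chi$, then the sets $X_k\setminus\bigcup_{l\in J\cap k}X_l$, for the first $\chi$ elements $k$ of $J$, would contradict our supposition. So $J$ has order type less than $\chi$, and $X_i=\bigcup_{k\in J}X_k$ has a code of the required kind. This proves the claim.

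If $\kappa$ is regular in $H$, we are done. Otherwise let $\chi$ be its cofinality in $H$, and choose in $H$ regular cardinals $\chi_\gamma<\kappa$, for $\gamma<\chi$, which are cofinal in $\kappa$. Using the claim and choice in $H$, take sequences of codes for disjoint nonempty sets $\langle Y_\gamma\colon\gamma<\chi\rangle$, and for each $\gamma$, for disjoint nonempty sets $\langle Z_{\gamma,\alpha}\colon\alpha<\chi_\gamma\rangle$. The products $Y_\gamma\times Z_{\gamma,\alpha}$, viewed as sets of reals, give the desired $\kappa$-sequence.
\end{proof}

\begin{theorem}[$\ad$]\label{thm:kappa}
Suppose there is no largest Suslin cardinal. If $\kappa$-determinacy holds, then every $\infty$-Borel set is Suslin.
\end{theorem}

\begin{proof}
Suppose not, and let $\langle Z_\alpha\colon\alpha<\kappa\rangle$ be the sets given by Lemma~\ref{lem:antichain}. The relation
\[
W=\bigcup_{\alpha<\beta<\kappa}Z_\alpha\times Z_\beta
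\]
is the union of the sets coded by a $\kappa$-sequence of short codes, so it is Suslin by Theorem~\ref{thm:unions}. But $W$ is wellfounded of rank $\kappa$, contradicting Lemma~\ref{lem:delta}(2).
\end{proof}

Combining this with Theorem~\ref{thm:main} identifies the first place where ordinal determinacy can fail.

\begin{corollary}[$\ad$]\label{cor:threshold}
Suppose every set of reals is $\infty$-Borel. Then exactly one of the following holds.
\begin{enumerate}
\item $\adp$ holds.
\item $\kappa<\Theta$, and $\lambda$-determinacy holds if and only if $\lambda<\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
The two alternatives are clearly incompatible. Suppose $\adp$ fails. By Theorem~\ref{thm:steelwoodin}, $\kappa<\Theta$ and there is no largest Suslin cardinal. A prewellordering of length $\kappa$ is $\infty$-Borel by hypothesis, and is not Suslin by Lemma~\ref{lem:delta}(2). So $\kappa$-determinacy fails by Theorem~\ref{thm:kappa}, and with it $\lambda$-determinacy for all $\lambda\ge\kappa$. For $\lambda<\kappa$ we apply Theorem~\ref{thm:main}.
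\end{proof}

\section{Questions}\label{sec:questions}

By Theorem~\ref{thm:main}, the first case of ordinal determinacy not known to follow from $\ad+\dc$ is $\lambda=\kappa$.

\begin{question}\label{q:kappa}
Assume $\ad+\dc$ and $\kappa<\Theta$. Does $\kappa$-determinacy hold?
\end{question}

The game in Theorem~\ref{thm:unions} shows where the difficulty lies. Once I has played $\alpha$, what remains is a game on $\eta_\alpha<\kappa$, in which I has no winning strategy. So II wins it, by Theorem~\ref{thm:main}. All that is missing is a way to choose these winning strategies for all $\alpha<\kappa$ at once.

When every set is $\infty$-Borel, Corollary~\ref{cor:threshold} shows that a positive answer to Question~\ref{q:kappa} would give all of ordinal determinacy. We do not know whether that hypothesis is needed.

\begin{question}
Assume $\ad+\dc$. Does $\kappa$-determinacy imply $\lambda$-determinacy for all $\lambda<\Theta$?
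\end{question}

If II is allowed to play only integers, then a strategy for I is a countable object, however large $\lambda$ is. This case resembles the games used in \cite{Becker,CFJ}, in which one player plays reals and the other plays integers, and it may be more accessible.

\begin{question}
Let $\lambda<\Theta$. Does $\ad+\dc$ imply the determinacy of all games with payoff $\pi^{-1}(A)$, for continuous $\pi$, in which I plays ordinals below $\lambda$ and II plays integers?
\end{question}

Finally, Corollary~\ref{cor:lr} avoids $\dc$ because $\dc$ holds in $L(\R)$.

\begin{question}
Is Theorem~\ref{thm:main} provable in $\zf+\ad$?
\end{question}

\end{document}
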